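\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage[a4paper,left=32mm,right=32mm,top=30mm,bottom=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\T{\mathbb T}
\def\e{\varepsilon}
\def\hu{\hat u}
\def\hm{\hat m}
\def\hl{\hat\lambda}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{The sharp interface limit of the Aviles--Giga gradient flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the gradient flow of the Aviles--Giga energy in a planar channel. We prove that suitably prepared solutions converge to the gradient flow of the cubic jump energy on solutions of the eikonal equation, as long as the limit is smooth, has no junctions, and satisfies an explicit stability condition. We also prove that the limit flow is well posed.
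\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the limit $\e\to0$, in two space dimensions, of the equation
\begin{equation}\label{eq:gf}\tag{GF}
\partial_tu_\e=-\e\Delta^2u_\e+\frac2\e\nabla\cdot\big((|\nabla u_\e|^2-1)\nabla u_\e\big).
\end{equation}
It is the $L^2$ gradient flow of the energy
\begin{equation}\label{eq:ag}\tag{AG}
E_\e(u)=\frac12\int\e|\nabla^2u|^2+\frac1\e(1-|\nabla u|^2)^2\,dx,
\end{equation}
proposed by Aviles and Giga \cite{AG87} for smectic liquid crystals. Equation \eqref{eq:gf} is a standard form of the regularized Cross--Newell equation for stripe patterns \cite{EINP00}, and it is the slope selection model of epitaxial growth \cite{KY03,LL03}. In both settings one sees large regions where the eikonal equation
\begin{equation}\label{eq:m}\tag{M}
|\nabla u|=1
\end{equation}
nearly holds, separated by thin folds. The basic question is how these folds move.

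The static theory is well developed. Sequences of bounded energy are compact, and their limits solve \eqref{eq:m} \cite{ADM99,DKMO01}. The entropies of Jin and Kohn \cite{JK00} give a lower bound \cite{AG99,ADM99} which, when $\nabla u\in BV$, is sharp \cite{CD07,Po07} and equals
\begin{equation}\label{eq:e}\tag{E}
E(u)=\frac16\int_{J_{\nabla u}}|\nabla^+u-\nabla^-u|^3\,d\mathcal H^1 .
\end{equation}
Beyond $BV$, De Lellis and Otto \cite{DO03} found a rectifiable jump set, and Ghiraldin and Lamy \cite{GL20} identified the solutions of finite entropy production as those with gradient in $B^{1/3}_{3,\infty}$. In a recent preprint, Tan, Wang and Wu \cite{TWW} show that the two Jin--Kohn productions control all the others and are concentrated on the jump set.

Much less is known about the dynamics. For the scalar Modica--Mortola energy the corresponding problem is classical: the Allen--Cahn equation converges to motion by mean curvature \cite{dMS95,Il93,FLS20}, and the Cahn--Hilliard equation to the Hele-Shaw flow \cite{ABC94}. Some potentials vanishing on disjoint manifolds have also been treated \cite{FLWZ23}. For \eqref{eq:gf} one has well-posedness at fixed $\e$ \cite{LL03} and a one-sided bound on the coarsening rate \cite{KY03}. In 2006 Glasner \cite{Gl06} used formal asymptotics to derive a free boundary problem in which the folds are coupled along the characteristics of \eqref{eq:m}, and interpreted it as a constrained gradient flow of \eqref{eq:e}. In the absence of junctions this gradient flow can be written as
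\begin{equation}\label{eq:ff}\tag{FF}
\begin{cases}
|\nabla u|=1,\qquad \partial_tu=\nabla\cdot(\lambda\nabla u)&\text{between the folds},\\[2pt]
[\lambda\nabla u\otimes\nabla u]\nu=\partial_\tau\big((4\sin\alpha-\frac83\sin^3\alpha)\tau\big)&\text{on the folds}.
\end{cases}
\end{equation}
Here $\lambda$ is a Lagrange multiplier, $\tau$ and $\nu$ are the tangent and the normal to a fold, brackets denote jumps, and $2\alpha$ is the angle between the two traces of $\nabla u$. To our knowledge, neither the well-posedness of \eqref{eq:ff} nor the convergence of \eqref{eq:gf} to it has been proved.

We establish both, in a periodic channel with no-flux boundary conditions. The definitions and the full statement are in Section~\ref{s:not}.

\begin{theorem*}
Let $u_0$ solve \eqref{eq:m}, with finitely many disjoint smooth folds, and let it be stable. Then:
\begin{itemize}
\item[(i)] $u_0$ generates a unique smooth solution $u$ of \eqref{eq:ff} for a short time;
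\item[(ii)] as long as $u$ remains smooth and stable, the solutions of \eqref{eq:gf} with suitably prepared initial data converge to $u$ at rate $\e$, and their energies and velocities converge as well.
\end{itemize}
\end{theorem*}

Stability is a first order differential inequality along each characteristic. It holds, for instance, if all folds have $2\alpha<\pi/2$ and their curvatures satisfy an explicit bound. A condition of this kind is needed. For the simplest patterns it is equivalent to $2\alpha<\pi/2$, and beyond this angle \eqref{eq:ff} is backward parabolic. We show that in the latter regime critical points of $E_\e$ can converge to a state at which $E$ has positive slope. Thus the Sandier--Serfaty scheme for the convergence of gradient flows \cite{SS04,Se11} cannot apply to \eqref{eq:ag} without restriction.

Our proof follows the plan of de Mottoni and Schatzman \cite{dMS95} and of Alikakos, Bates and Chen \cite{ABC94}: we construct accurate approximate solutions, and we bound the linearized operator from below uniformly in $\e$. The first step starts from the Cole--Hopf profile familiar from \cite{EINP00}. The second step is the main difficulty. For phase field equations the spectral bound \cite{Ch94,dMS95} is local, because the potential is uniformly convex away from the interface. Here, away from the folds, the symbol of the linearized operator at a wave vector $k\perp\nabla u$ is
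\[
\e|k|^4+\lambda|k|^2 .
\]
The multiplier $\lambda$ takes negative values even in the simplest moving patterns, and where it does the minimum of this symbol is $-\lambda^2/4\e$. Freezing the coefficients therefore predicts a violent instability.

This instability does not occur, because a transverse perturbation is carried along the characteristic to the folds, where it costs energy. We capture the effect by testing the second variation of the Jin--Kohn entropy productions against a frame which rotates along each characteristic, from the frame of one fold to that of the next. Variable frames appear in the static lower bounds \cite{AG99,ADM99}. In our argument the \emph{derivative} of the frame supplies the missing coercivity.

The result does not cover the whole of Glasner's picture: junctions, topological changes and general initial data remain open. Section~\ref{s:not} describes the limit flow, Section~\ref{s:main} proves the theorem, and Section~\ref{s:cor} discusses the stability condition and its failure.

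\section{Notation and statement of the result}\label{s:not}

Let $\Omega=(0,L)\times\R/\Z$. We prescribe a mean slope $\beta\in(0,1)$ along the channel, meaning that $u_\e-\beta x_2$ is periodic in $x_2$, and we impose
\[
\partial_1u_\e=\partial_1\Delta u_\e=0\qquad\text{on }\partial\Omega .
\]
By reflection, this amounts to solving \eqref{eq:gf} on $\T=\R/2L\Z\times\R/\Z$ among functions which are even in $x_1$. We work on $\T$ throughout, and $\|\cdot\|$ is the $L^2$ norm. Smooth data give a unique global smooth solution, since the equation is semilinear and subcritical in the energy space; see \cite{LL03}. We identify $\R^2$ with $\C$, so that $p^\perp=ip$. The constants implied by $\lesssim$ and $O(\cdot)$ do not depend on $\e$ or on time.

\begin{definition}
An even Lipschitz solution $u$ of \eqref{eq:m}, with mean slope $\beta$, is a \emph{fold pattern} if there are disjoint smooth closed curves
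\[
\Gamma_0=\{x_1=0\},\quad\Gamma_1,\ \dots,\quad\Gamma_N=\{x_1=L\},
\]
cutting $\Omega$ into annuli $\Omega_1,\dots,\Omega_N$, such that:
\begin{itemize}
\item $u$ is smooth on each $\overline\Omega_j$, and $\overline\Omega_j$ is foliated by integral curves of $\nabla u$ which join its two boundary curves;
\item $\nabla u$ jumps at every point of each $\Gamma_j$, and its traces are neither tangent nor normal to $\Gamma_j$.
\end{itemize}
\end{definition}

The curves $\Gamma_j$ and their mirror images are the \emph{folds}, and $\Gamma$ is their union. The regions between them are the \emph{facets}. The integral curves of $m:=\nabla u$ are straight segments, called \emph{rays}. A family of fold patterns is \emph{smooth} if the folds depend smoothly on the parameter and $u$ is jointly smooth up to the boundary of each facet.

On a fold, let $\nu$ be a unit normal pointing to the side $+$, and put $[f]=f^+-f^-$. The traces of $m$ are
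\[
m^\pm=\cos\alpha\,\tau\pm\sigma\sin\alpha\,\nu,\qquad 0<\alpha<\pi/2,
\]
where $\tau$ is a unit tangent, $\sigma=1$ on a \emph{valley} and $\sigma=-1$ on a \emph{ridge}. Each ray runs from a valley to a ridge, and $E(u)=\frac43\int_\Gamma\sin^3\alpha\,d\mathcal H^1$. The map $u\mapsto-u$ preserves all our equations and exchanges ridges and valleys, so local computations will be made at a valley.

Write $\partial_m=m\cdot\nabla$. Differentiating \eqref{eq:m} in a facet gives
\begin{equation}\label{eq:hess}
\nabla^2u=\Delta u\;m^\perp\otimes m^\perp,\qquad\partial_m\Delta u=-(\Delta u)^2 .
\end{equation}
Let $\xi:\T\to\R/\Z$ be the continuous even function which is constant on rays and equals $x_2$ on $\Gamma_0$. Its level sets in $\Omega$ are chains of $N$ rays. Put $\omega=1/|\nabla\xi|$. This function does not jump across the folds, because $|\partial_\tau\xi|=\sin\alpha/\omega^\pm$. Since $\nabla\xi=\pm m^\perp/\omega$ is curl free,
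\begin{equation}\label{eq:width}
\partial_m\omega=\omega\Delta u,\qquad\omega\,\nabla\cdot(fm)=\partial_m(\omega f).
\end{equation}
By \eqref{eq:hess}, $\partial_m\omega$ is constant on rays. Finally, for a function $k$ with traces on $\Gamma$ we set
\[
\mathcal B^\pm(k)=-\sigma\Big(2\cos2\alpha\;k^\pm+\frac43\sin^2\alpha\,(k^\pm-k^\mp)\Big).
\]

\begin{definition}
The \emph{stress} $\lambda$ and the \emph{velocity} $V$ of a fold pattern are determined by
\begin{equation}\label{eq:stress}
\partial_mV=0,\quad V=\nabla\cdot(\lambda m)\quad\text{in the facets},\qquad\lambda^\pm=\mathcal B^\pm(\Delta u)\quad\text{on }\Gamma .
\end{equation}
A \emph{fold flow} is a smooth family of fold patterns such that $\partial_tu=V$.
\end{definition}

Problem \eqref{eq:stress} has exactly one solution. Indeed, by \eqref{eq:width}, on each ray $V\int\omega$ is the difference of the end values of $\omega\lambda$, and $\lambda$ is then found by integration. The next lemma recovers the gradient structure observed in \cite{Gl06}.

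\begin{lemma}\label{l:grad}
The boundary conditions in \eqref{eq:stress} and \eqref{eq:ff} are equivalent. Along any smooth family of fold patterns,
\[
\frac{d}{dt}E(u)=-\int_\T V\,\partial_tu\,dx .
\]
\end{lemma}

\begin{proof}
At a valley write $\partial_\tau\tau=\kappa\nu$. Differentiating $m^\pm$ along the fold and comparing with \eqref{eq:hess}, we find
\begin{equation}\label{eq:curv}
\kappa\pm\partial_\tau\alpha=\mp\sin\alpha\,\Delta u^\pm .
\end{equation}
Let $\mathcal T=4\sin\alpha-\frac83\sin^3\alpha$, so that $d\mathcal T/d\alpha=4\cos\alpha\cos2\alpha$. The two components of the condition in \eqref{eq:ff} are
\[
\sin\alpha\cos\alpha\,(\lambda^++\lambda^-)=\partial_\tau\mathcal T,\qquad\sin^2\alpha\,[\lambda]=\mathcal T\kappa .
\]
By \eqref{eq:curv} they read
\begin{equation}\label{eq:sumdiff}
\lambda^++\lambda^-=-2\cos2\alpha\,(\Delta u^++\Delta u^-),\qquad[\lambda]=-\Big(2-\frac43\sin^2\alpha\Big)[\Delta u],
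\end{equation}
which is $\lambda^\pm=\mathcal B^\pm(\Delta u)$.

Now parametrize each fold as $X(s,t)$, where $s=u$ is the height. Then $|\partial_sX|=1/\cos\alpha$, and the energy of the fold is $\int f(|\partial_sX|)\,ds$ with $f(1/\cos\alpha)=4\sin^3\alpha/(3\cos\alpha)$. One has $f'(1/\cos\alpha)=\mathcal T$. Since $\partial_tu^\pm+m^\pm\cdot\partial_tX=0$ and $\partial_m\partial_tu=0$,
\[
\frac{d}{dt}E=-\int_\Gamma\partial_\tau(\mathcal T\tau)\cdot\partial_tX=\int_\Gamma[\lambda\,\partial_tu\;m\cdot\nu]=-\int_\T V\partial_tu .\qedhere
\]
\end{proof}

\begin{definition}
A fold pattern is \emph{stable} if on each closed facet there is a smooth function $\zeta$ with
\begin{equation}\label{eq:st}\tag{ST}
|\zeta|<1,\qquad\zeta=\sigma\cos2\alpha\ \text{ on }\Gamma,\qquad\lambda+2\zeta\Delta u-2\partial_m\zeta>0 .
\end{equation}
\end{definition}

Stability is an open condition, and \eqref{eq:st} is convex in $\zeta$. Along a smooth family of stable patterns, a partition of unity therefore gives a choice of $\zeta$ which is smooth in the parameter. Proposition~\ref{p:crit} gives an explicit criterion for stability.

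\begin{theorem}\label{t:main}
\emph{(i)} For every stable fold pattern $u_0$ there are $T>0$ and a unique fold flow on $[0,T]$ starting from $u_0$.

\emph{(ii)} Let $u$ be a fold flow on an interval $[0,T]$, stable at every time. There are smooth even functions $u_\e^0$, converging uniformly to $u(0)$, with the following property. If $u_\e$ are smooth solutions of \eqref{eq:gf} with $\|u_\e(0)-u_\e^0\|=o(\e^4)$, then for small $\e$
\[
\sup_{0\le t\le T}\|u_\e(t)-u(t)\|\lesssim\e .
\]
Moreover $\partial_tu_\e\to\partial_tu$ in $L^2_{\rm loc}(0,T;L^2(\T))$, and for every $t\in(0,T)$
\[
E_\e(u_\e(t))\to E(u(t)),\qquad\nabla u_\e(t)\to\nabla u(t)\quad\text{in }L^4(\T).
\]
\end{theorem}

\section{Proof of the main theorem}\label{s:main}

Part (i) is Proposition~\ref{p:1}. Part (ii) will be deduced from Propositions~\ref{p:2} and~\ref{p:3}.

\subsection{Stability implies well-posedness}

\begin{proposition}\label{p:1}
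Every stable fold pattern generates a fold flow for a short time. This flow is unique as long as it remains stable.
\end{proposition}

The velocity depends nonlocally on the pattern. In the coordinate $\xi$, however, the linearized problem is a local parabolic system.

\begin{lemma}\label{l:lin}
Let $u$ be a smooth family of stable fold patterns on $[0,T]$. Consider the problem
\begin{equation}\label{eq:lin}
\begin{gathered}
\partial_m\phi=0,\qquad\partial_t\phi-\nabla\cdot(\mu m+\lambda\nabla\phi)=f\qquad\text{in the facets},\\
\mu^\pm=\mathcal B^\pm(\Delta\phi)+\mathcal C^\pm\phi+g^\pm\qquad\text{on }\Gamma,
\end{gathered}
\end{equation}
where $\mathcal C^\pm\phi$ are linear combinations of the traces of $\phi$ and $\nabla\phi$. Assume that coefficients and data are smooth and respect the reflection. Then, for every smooth even initial value of $\phi$ which is constant on rays, there is a unique even solution $(\phi,\mu)$, smooth on the closed facets.
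\end{lemma}

\begin{proof}
In $\Omega_j$ write $\phi=\phi_j(\xi,t)$. Up to terms of order at most one in $\xi$, we have $\partial_t\phi=\partial_t\phi_j$ and $\Delta\phi=\omega^{-2}\partial_\xi^2\phi_j$. Multiply the second equation by $\omega$ and integrate along a ray. By \eqref{eq:width} and the boundary condition,
\begin{equation}\label{eq:sys}
A_j\partial_t\phi_j=B_j\partial_\xi^2\phi_j+\sum_{\text{ends}}\frac{4\sin^2\alpha}{3\omega}\,\partial_\xi^2(\phi_j-\phi_{j'})+\dots
\end{equation}
The dots stand for lower order terms and data, all at the same value of $\xi$. The index $j'$ is that of the adjacent facet, with $\phi_{j'}=\phi_j$ at $\Gamma_0$ and $\Gamma_N$. The coefficients are $A_j=\int_{\rm ray}\omega$ and
\[
B_j=\sum_{\text{ends}}\frac{2\cos2\alpha}{\omega}+\int_{\rm ray}\frac\lambda\omega=\int_{\rm ray}\frac{\lambda+2\zeta\Delta u-2\partial_m\zeta}{\omega}>0 .
\]
As $\omega$ does not jump, the sum in \eqref{eq:sys} defines a symmetric nonnegative matrix. Hence \eqref{eq:sys} is a strictly parabolic linear system on $\R/\Z$, and it has a unique smooth solution. It is exactly the condition under which $\mu$, obtained by integration along the rays, takes the required values at both ends.
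\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:1}]
We use the Nash--Moser theorem in Hamilton's form \cite[Theorem III.1.1.1]{Ha82a}: a smooth tame map between tame Fr\'echet spaces is a local diffeomorphism on any open set where its derivatives have a smooth tame family of inverses. We also use that nonlinear differential operators, composition and inversion of diffeomorphisms are smooth tame \cite[II.2]{Ha82a}, and that the solution of a linear strictly parabolic system on a closed manifold is a smooth tame function of its coefficients and data \cite[\S\S5--6]{Ha82b}.

In each facet of $u_0$ fix a closed curve $C_j$ crossing every ray once and transversally. By the method of characteristics, nearby patterns are parametrized by $h=(h_j)$, where $h_j=(u-\beta x_2)|_{C_j}$. The fold flow takes the form $\partial_th=\mathcal F(h)$, with $\mathcal F_j=V|_{C_j}$.

The ray through a point of $C_j$, lifted to the graph of $u$, is a line determined by the first jet of $h_j$ at that point. It meets the graph over the next facet transversally. The implicit function theorem thus gives a diffeomorphism $C_j\to C_{j+1}$ which matches consecutive rays. It is obtained by inverting a diffeomorphism built from the first jets of $h_j$ and $h_{j+1}$, so it is a smooth tame function of $h$. The value of $\mathcal F_j$ is a smooth function of the second jets of $h_{j-1},h_j,h_{j+1}$ at matched points. Hence $\mathcal F$ is smooth tame.

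Let $\phi,\mu,\dot V$ be variations of $u,\lambda,V$. From \eqref{eq:m} and \eqref{eq:stress},
\[
\partial_m\phi=0,\qquad\dot V=\nabla\cdot(\mu m+\lambda\nabla\phi),\qquad\partial_m\dot V=-\nabla\phi\cdot\nabla V .
\]
A fold is displaced by $-[\phi]/[m\cdot\nu]$, and the variation of $\alpha$ is of first order in $\phi$. So $\mu$ satisfies a boundary condition as in \eqref{eq:lin}. Also $\dot V|_{C_j}$ differs from the $\omega$-weighted mean of $\dot V$ on the ray by first order terms. Consequently, after each $C_j$ is reparametrized by $\xi$, the operator $\partial_t-D\mathcal F(h)$ is a system of the form \eqref{eq:sys}. The Nash--Moser theorem therefore applies to
\[
\mathcal P(h)=(\partial_th-\mathcal F(h),\,h(0))
\]
on smooth families close to $u_0$.

For existence we argue as in \cite[\S5]{Ha82b}. Choose a family $\tilde h$ whose Taylor series at $t=0$ is the one dictated by the equation and by the initial value $h^0$. Then $\mathcal P(\tilde h)=(f,h^0)$ with $f$ flat at $t=0$. Extend $f$ by zero to $t<0$. For small $\delta>0$ the pair $(f(\cdot-\delta),h^0)$ lies in the range of $\mathcal P$, and its preimage solves the equation on $[0,\delta]$.

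Two solutions $h,h'$ have the same Taylor series at $t=0$. If $\chi$ is a cutoff equal to $1$ on $[0,1]$, then $h_\delta=h+\chi(t/\delta)(h'-h)$ tends to $h$ in $C^\infty$, and $\mathcal P(h_\delta)=(f_\delta,h^0)$ with $f_\delta=0$ on $[0,\delta]$. For small $\delta$ the path $s\mapsto\mathcal P^{-1}(sf_\delta,h^0)$ joins $h$ to $h_\delta$. Its derivative vanishes on $[0,\delta]$, by uniqueness for \eqref{eq:sys}. Thus $h=h'$ on $[0,\delta]$, and uniqueness follows by continuation.
\end{proof}

\subsection{Stable fold flows admit approximate solutions}

From now on $u$ is as in Theorem~\ref{t:main}(ii). We write
\[
\theta(z)=\tanh z,\qquad\psi=\theta'=1-\theta^2,\qquad\rho^\pm=\tfrac12(1\pm\theta).
\]
A smooth function of $z$ and of other variables is \emph{rapidly decreasing} if it is $O(|z|^{-k})$ for every $k$, together with all its derivatives, uniformly in the other variables. Near a valley we prolong the rays from both sides. This gives smooth solutions $u^\pm$ of \eqref{eq:m} in a full neighborhood of the fold, with $u=\max(u^+,u^-)$. We put
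\begin{equation}\label{eq:ry}
r=\tfrac12(u^+-u^-),\qquad y=\tfrac12(u^++u^-).
\end{equation}
These are orthogonal coordinates near the fold $\{r=0\}$, with $y$ defined modulo $\beta$.

\begin{proposition}\label{p:2}
For every $n$ there are smooth even functions $\hu=\hu_\e$ which solve \eqref{eq:gf} on $[0,T]$ up to a residual of size $O(\e^n)$ in $C^1(\T)$. Up to errors smaller than every power of $\e$ in every $C^k$, they have the following form.

Away from the folds $\hu=U(x,t,\e)$. For each facet, $U$ is smooth in a neighborhood of the closed facet, up to $\e=0$, and on the facet
\[
U=u+O(\e),\qquad|\nabla U|^2=1+\tfrac\e2\lambda+O(\e^2).
\]
Near a valley the two functions $U^\pm$ equal $u^\pm$ at $\e=0$, and
\begin{equation}\label{eq:ansatz}
\begin{gathered}
\hu=S+\e\log(2\cosh z)+\e^2W(z,x,t,\e),\\
S=\frac{U^++U^-}2,\qquad Z=\frac{U^+-U^-}2,\qquad z=\frac Z\e,
\end{gathered}
\end{equation}
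with $W$ rapidly decreasing. Near a ridge the same holds for $-\hu$.
\end{proposition}

The correction $W$ is governed by the operator $\mathcal LW=\big(W_{zzz}-(4-6\psi)W_z\big)_z$.

\begin{lemma}\label{l:ode}
Every Schwartz function $F$ on $\R$ can be written uniquely as
\[
F=\mathcal LW+c_1\psi+c_2\psi'
\]
with $W$ Schwartz. Here $c_1=\frac12\int F$ and $c_2=-\frac34\int F\theta$, and $F\mapsto W$ is linear and continuous.
\end{lemma}

\begin{proof}
The operator $\partial_z^2-4+6\psi$ is self-adjoint and Fredholm, and its kernel is spanned by $\psi$. As its potential tends rapidly to $-4$, it maps the Schwartz space onto the Schwartz functions orthogonal to $\psi$. If $\int F=\int F\theta=0$, then $F$ has a Schwartz primitive orthogonal to $\psi$. This determines $W_z$ up to a multiple of $\psi$, which is fixed by $\int W_z=0$. Conversely, $\mathcal LW$ is always orthogonal to $1$ and $\theta$. It remains to note that $\int\psi=2$, $\int\psi'\theta=-\frac43$ and $\int\psi\theta=\int\psi'=0$.
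\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:2}]
\emph{Step 1: the residual near a valley.} Let $U^\pm,\Lambda^\pm$ be arbitrary smooth functions, with $U^\pm$ close to $u^\pm$. Let $W=W(z,y,t)$ be rapidly decreasing, and define $\hu$ by \eqref{eq:ansatz}. Put $a=|\nabla Z|$, $\bar\Lambda=\rho^+\Lambda^++\rho^-\Lambda^-$ and
\[
R_0^\pm=|\nabla U^\pm|^2-1-\tfrac\e2\Lambda^\pm,\qquad R_1^\pm=\partial_tU^\pm+\e\Delta^2U^\pm-\nabla\cdot(\Lambda^\pm\nabla U^\pm).
\]
We have $\nabla\hu=\nabla S+(\theta+\e W_z)\nabla Z+\e^2W_y\nabla y$, and
\begin{align}
|\nabla S+\theta\nabla Z|^2-1&=-a^2\psi+\tfrac\e2\bar\Lambda+\rho^+R_0^++\rho^-R_0^-,\notag\\
\nabla S\cdot\nabla Z&=\tfrac\e8[\Lambda]+\tfrac14[R_0].\label{eq:orth}
\end{align}
We write $\equiv$ for equality up to terms containing $R_0^\pm$ or a derivative of it. In this step $O(\e)$ means $\e$ times a polynomial in $\e$, $\theta$ and the derivatives of $W,U^\pm,\Lambda^\pm,y$. The stress of $\hu$ is
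\[
\hl:=\frac2\e(|\nabla\hu|^2-1)\equiv-\frac2\e a^2\psi+\bar\Lambda+4a^2\theta W_z+O(\e).
\]
Since $\psi'=-2\theta\psi$, the terms of order $1/\e$ in the direction $\nabla Z$ cancel in the flux:
\[
\hl\nabla\hu-\e\nabla\Delta\hu\equiv\hl\nabla S+(\bar\Lambda\theta-\psi\Delta Z)\nabla Z-\psi\nabla(a^2)+a^2\big((4-6\psi)W_z-W_{zzz}\big)\nabla Z+O(\e).
\]
Take the divergence, and use \eqref{eq:orth} in the term $\e^{-1}\hl_z\nabla S\cdot\nabla Z$. This gives
\begin{equation}\label{eq:res}
\partial_t\hu+\e\Delta^2\hu-\nabla\cdot(\hl\nabla\hu)\equiv\rho^+R_1^++\rho^-R_1^-+\frac1\e\big(a^4\mathcal LW+F_0+\e F_1\big),
\end{equation}
where
\[
F_0=-a^2(\bar\Lambda\theta)_z+2\psi\,\nabla\cdot(a^2\nabla S)+\psi'\Big(\tfrac14a^2[\Lambda]+\nabla\cdot(a^2\nabla Z)\Big).
\]
The term $F_1$ is a polynomial of the type described above. It vanishes when $\theta=\pm1$ and $W=0$, so it is rapidly decreasing. Each term omitted from \eqref{eq:res} is the product of $R_0^\pm$, or a derivative of it, with a power of $\e$ no worse than $\e^{-2}$ and a bounded factor which decreases rapidly as $z\to\mp\infty$.

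\emph{Step 2: the inner expansion.} Use $(Z,y)$ as coordinates. In the last bracket of \eqref{eq:res}, substitute $Z=\e z$ and $W=\sum_{k\le J}\e^kW_k$, and expand in $\e$. The coefficient of $\e^k$ is $a^4|_{Z=0}\,\mathcal LW_k$ plus a rapidly decreasing function which involves only $W_0,\dots,W_{k-1}$. By Lemma~\ref{l:ode} there is a unique choice of the $W_k$ for which the bracket equals
\[
\sum_{k\le J}\e^k(\mathcal N_k^1\psi+\mathcal N_k^2\psi')+\e^{J+1}\times(\text{a rapidly decreasing function}),
\]
with $\mathcal N_k=(\mathcal N_k^1,\mathcal N_k^2)$ independent of $z$. Both $W_k$ and $\mathcal N_k$ are smooth functions of finitely many derivatives of $U^\pm,\Lambda^\pm$ at the point $Z=0$ with the given coordinates $y,t$. At $\Gamma_0$ and $\Gamma_N$, for data which respect the reflection, uniqueness shows that $W_k$ is even in $z$ and $\mathcal N_k^2=0$.

Integrating $F_0$ against $1$ and $\theta$ we obtain, on $\{Z=0\}$,
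\[
\mathcal N_0^1=2\nabla\cdot(a^2\nabla S)-\tfrac12a^2(\Lambda^++\Lambda^-),\qquad\mathcal N_0^2=\nabla\cdot(a^2\nabla Z)+\tfrac34a^2[\Lambda].
\]
Suppose that at a point of the fold $\nabla U^\pm=m^\pm$ and $\nabla^2U^\pm=k^\pm(m^\pm)^\perp\otimes(m^\pm)^\perp$. Then $a=\sin\alpha$, and from $\nabla(a^2)=2\nabla^2Z\,\nabla Z$ we find
\[
\nabla\cdot(a^2\nabla S)=-\tfrac12a^2\cos2\alpha\,(k^++k^-),\qquad\nabla\cdot(a^2\nabla Z)=\tfrac12a^2(3-2a^2)[k].
\]
In view of \eqref{eq:sumdiff}, $\mathcal N_0=0$ is then equivalent to $\Lambda^\pm=\mathcal B^\pm(k)$.

This has two consequences. First, $\mathcal N_0(u,\lambda)=0$. Second, if $\partial_m\phi=0$ then $\nabla^2\phi=\Delta\phi\;m^\perp\otimes m^\perp$ up to first order terms. For such $\phi$, prescribing $D\mathcal N_0(u,\lambda)(\phi,\mu)$ is therefore a boundary condition of the form in \eqref{eq:lin}.

\emph{Step 3: the outer expansion.} We look for $U=\sum_{k\le J}\e^kU_k$ and $\Lambda=\sum_{k\le J}\e^k\Lambda_k$ such that, up to $O(\e^{J+1})$,
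\[
R_0=R_1=0\quad\text{on the closed facets of }u,\qquad\sum_{k\le J}\e^k\mathcal N_k(U,\Lambda)=0\quad\text{at each fold}.
\]
The Taylor coefficients in $\e$ of the last expression depend only on the jets of the $U_k,\Lambda_k$ on $\Gamma$. At order zero we take $(U_0,\Lambda_0)=(u,\lambda)$. At order $k\ge1$ the equations prescribe
\[
\partial_mU_k,\qquad\partial_tU_k-\nabla\cdot(\Lambda_km+\lambda\nabla U_k),\qquad D\mathcal N_0(u,\lambda)(U_k,\Lambda_k)
\]
in terms of the previous coefficients. Subtract a particular solution of the first equation, found by integration along the rays. What remains is \eqref{eq:lin}, which we solve with zero initial value by Lemma~\ref{l:lin}. We extend $U_0$ across the folds as $u^\pm$, and the other coefficients in any smooth way that respects the reflection.

\emph{Step 4: conclusion.} Insert these $U,\Lambda$ in Steps 1 and 2. The Taylor coefficients of $R_0^\pm$ and $R_1^\pm$ up to order $J$ vanish on their own facet, hence to infinite order at the fold. On the other side of the fold they are multiplied by factors which decrease rapidly in $|r|/\e$. So the residual is $O(\e^{J-1})$, and its gradient is $O(\e^{J-2})$. At a fixed distance from the fold, \eqref{eq:ansatz} differs from $U^\pm$ by less than any power of $\e$. We glue the two with a fixed cutoff and take $J=n+2$.
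\end{proof}

\subsection{Stability implies a spectral bound}

Let $\hu$ be given by Proposition~\ref{p:2}, with $n\ge1$, and put $\hm=\nabla\hu$ and $\hl=\frac2\e(|\hm|^2-1)$. Time is fixed in this subsection, and all estimates are uniform on $[0,T]$. The second variation of $E_\e$ at $\hu$ is
\[
Q(v)=\int_\T\e(\Delta v)^2+\frac4\e(\hm\cdot\nabla v)^2+\hl|\nabla v|^2\,dx .
\]
We use the same letter for a quadratic form and for its polarization.

\begin{proposition}\label{p:3}
There are $c,C>0$ such that, for small $\e$ and every $v\in C^\infty(\T)$,
\[
Q(v)\ge c\,\e^3\|\Delta v\|^2-C\|v\|^2 .
\]
\end{proposition}

Let $\partial=\partial_1+i\partial_2$ and $\bar\partial=\partial_1-i\partial_2$, so that $\partial v=\nabla v$ for real $v$. A gradient field $w$ satisfies $\partial\bar w=\bar\partial w$, and therefore
\begin{equation}\label{eq:jk}
2(|w|^2-1)\partial w=\partial(w^2\bar w-2w)-\tfrac13\bar\partial(w^3).
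\end{equation}
Up to normalization, the real and imaginary parts of \eqref{eq:jk} are the two entropy identities of Jin and Kohn \cite{JK00}. We need their quadratic part.

\begin{lemma}\label{l:jk}
For every Lipschitz function $K:\T\to\C$ one has $Q(v)=P(v)+\int M(\nabla v)\,dx$, where
\begin{align*}
P(v)&=\int\e\Big|\partial^2v+\frac2\e K\,(\hm\cdot\nabla v)\Big|^2+\frac4\e(1-|K|^2)(\hm\cdot\nabla v)^2\,dx,\\
M(p)&=\big(\hl+2\re(\bar K\partial^2\hu)\big)|p|^2+\re\Big(\partial\bar K\,\big(\overline{\hm}p^2+2\hm|p|^2\big)-\bar\partial\bar K\,\hm p^2\Big).
\end{align*}
\end{lemma}

\begin{proof}
Put $p=\partial v$ and $w=\hm+sp$ in \eqref{eq:jk}. The coefficient of $s^2$ gives
\[
4(\hm\cdot p)\partial^2v+2|p|^2\partial^2\hu=\partial\big(\overline{\hm}p^2+2\hm|p|^2\big)-\bar\partial(\hm p^2).
\]
Multiply by $\bar K$, integrate by parts and take real parts. This expresses the cross term $4\int(\hm\cdot p)\re(\bar K\partial^2v)$ of $P$. The claim follows, since $\int|\partial^2v|^2=\int(\Delta v)^2$.
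\end{proof}

Let $M_0$ be the form obtained from $M$, in each facet, on replacing $\hu,\hm,\hl$ by $u,m,\lambda$. The next lemma explains the definition of stability.

\begin{lemma}\label{l:frame}
There is a continuous $K$, smooth on the closed facets, such that $|K|\le1$, $|K|=1$ near $\Gamma$, $K=\sigma\nu^2$ on $\Gamma$, and $M_0(m^\perp)>0$ on the closed facets.
\end{lemma}

\begin{proof}
On a fold, $-\sigma\bar m^2\nu^2$ has modulus one and real part $\sigma\cos2\alpha=\zeta$. So the first three properties hold for
\[
K=-m^2\big(\zeta+is\sqrt{1-\zeta^2}\big),
\]
where $s$ is a smooth function on the facet, with values in $[-1,1]$, equal to the appropriate sign near each fold. By \eqref{eq:hess}, $\partial^2u=-m^2\Delta u$, hence $\re(\bar K\partial^2u)=\zeta\Delta u$. For $p=im$ the last term of $M_0$ is
\[
\re(m\,\partial\bar K+m^3\bar\partial\bar K)=2\re(m^2\partial_m\bar K)=-2\partial_m\zeta,
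\]
because $\bar m\partial+m\bar\partial=2\partial_m$ and $\partial_mm=0$. Thus $M_0(m^\perp)=\lambda+2\zeta\Delta u-2\partial_m\zeta$.
\end{proof}

Let $d=\dist(\cdot,\Gamma)$ and $d_\e=\e^{7/8}$. From now on $P$ and $M$ are the forms of Lemma~\ref{l:jk} for the function
\[
K_\e=\big(1-\delta(d-d_\e)_+\big)K,
\]
with $K$ from Lemma~\ref{l:frame} and $\delta>0$ small. On $\{d\ge d_\e\}$ the function $\hu$ agrees with $U$ up to negligible errors, so $M=M_0+O(\delta)+O(\e)$ there. We fix $\delta$, independently of $\e$, so small that for some $c_0,C_0>0$
\begin{equation}\label{eq:far}
M(p)\ge c_0|p|^2-C_0(\hm\cdot p)^2,\qquad1-|K_\e|^2\ge\tfrac12\delta d\qquad\text{on }\{d\ge2d_\e\}.
\end{equation}
Note that $P\ge0$.

Near a valley we use the coordinates \eqref{eq:ry} for $|r|<2r_0$. We write $\nabla r=a\nu$ and $\nabla y=b\tau$, with $a,b>0$ and $a^2+b^2=1$; this extends the frame of the fold. We have $z=r/\e+z_1$ with $z_1$ smooth in $(x,\e)$. Call a function \emph{regular} if, on each side of the fold, it has the form $f(z,x,\e)$, where $f$ has bounded derivatives of all orders and $f_z$ is rapidly decreasing. By \eqref{eq:ansatz} the functions
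\begin{equation}\label{eq:reg}
\frac{\hm-\nabla y-\theta\nabla r}{\e},\qquad\hl+\frac2\e a^2\psi,\qquad\partial^2\hu-\frac1\e a^2\nu^2\psi
\end{equation}
are regular. So is $(K-\nu^2)\psi/\e$, since $K=\nu^2$ at $r=0$. It follows that $\partial^2\hu+\frac12K\hl$ is regular. The coefficients of $M$ are likewise regular on $\{d<d_\e\}$, and they are bounded on all of $\T$.

A displacement of the fold produces a large gradient, which we separate from the rest. Let $\chi(r)$ be a cutoff supported in $(-2r_0,2r_0)$ and equal to $1$ on $[-r_0,r_0]$. Given $v$, put
\[
Y(y)=\e\,\frac{v_r}{\psi}\Big|_{r=0},\qquad e=\frac1\e\,Y\chi\psi\,\nabla r .
\]
We do this at every fold, and we keep the notation $e$ and $\|Y\|^2$ for the sums over the folds. Finally we set
\[
q=\nabla v-e,\qquad H=P(v)+\|q\|^2+\|Y\|^2 .
\]
Since $\e\|e\|^2\lesssim\|Y\|^2$,
\begin{equation}\label{eq:gradH}
\e\|\nabla v\|^2\lesssim H .
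\end{equation}
The proof of Proposition~\ref{p:3} rests on two more lemmas. The first says that $q$ does not concentrate in the layer.

\begin{lemma}\label{l:layer}
For $|r|\le r_0$ one has $\displaystyle\int|q(r,y)|^2dy\lesssim(1+|r|/\e)^3H$.
\end{lemma}

\begin{proof}
In this proof, norms and double integrals refer to $dr\,dy$ on $\{|r|<2r_0\}$. Let $\gamma=a^2/b^2$ and
\[
F=\gamma\Big(v_{rr}+\frac2\e\theta v_r\Big)+\frac2\e v_y-v_{yy}.
\]

\emph{Step 1: what $P$ controls.} By \eqref{eq:reg},
\[
\bar\nu^2\partial^2v+\frac2\e\hm\cdot\nabla v=b^2F\pm2iab\,v_{ry}+O(|\nabla v|).
\]
As $|K_\e-\nu^2|\lesssim|r|$, replacing $K_\e$ by $\nu^2$ in the first term of $P$ costs at most a multiple of $\e^{-1}\iint r^2(\hm\cdot\nabla v)^2$. The part of this integral on $\{d\ge2d_\e\}$ is $O(P(v))$ by \eqref{eq:far}. The rest is at most a multiple of
\[
\e^{-1}d_\e^2\|q\|^2+\e^{-1}\|re\|^2\lesssim H .
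\]
Together with \eqref{eq:gradH} this gives
\begin{equation}\label{eq:F}
\e\|F\|^2+\e\|v_{ry}\|^2\lesssim H .
\end{equation}

\emph{Step 2: the second tangential derivative.} Apply $\e\chi\partial_y$ to the definition of $F$. We have
\[
\partial_y(\gamma v_{rr})=\partial_r(\gamma v_{ry}+\gamma_yv_r)-\partial_y(\gamma_rv_r),
\]
and $\partial_y\theta$ is bounded. Therefore
\[
(2-\e\partial_y)(\chi v_{yy})=G_0+\e\partial_rG_1+\e\partial_yG_2,\qquad|G_k|\lesssim|F|+|v_{ry}|+|\nabla v|,
\]
with $G_k$ supported in the support of $\chi$. Moreover
\[
\e\partial_r(\chi v_{yy})=\e\partial_yG_3,\qquad G_3=\chi v_{ry}+\chi'v_y .
\]
Take the Fourier transform on the cylinder, with dual variable $k$, and add the squared moduli of these two equations. We get
\[
(4+\e^2|k|^2)\,|\widehat{\chi v_{yy}}|^2\le(1+\e^2|k|^2)\sum_{j=0}^3|\widehat G_j|^2 .
\]
By Plancherel's theorem, \eqref{eq:gradH} and \eqref{eq:F},
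\begin{equation}\label{eq:vyy}
\e\|\chi v_{yy}\|^2\lesssim H .
\end{equation}

\emph{Step 3: the tangential component.} Multiply the definition of $F$ by $\e\chi^2v_{yy}$ and integrate. Put $\varpi=\chi^2\gamma$. We have $\iint\chi^2v_yv_{yy}=0$ and
\[
\iint\varpi v_{rr}v_{yy}=\iint\varpi v_{ry}^2-\varpi_rv_rv_{yy}+\varpi_yv_rv_{ry}.
\]
So \eqref{eq:gradH}, \eqref{eq:F} and \eqref{eq:vyy} show that the remaining term,
\[
2\iint\varpi\theta v_rv_{yy}=\iint\partial_r(\varpi\theta)v_y^2-2\iint\partial_y(\varpi\theta)v_rv_y,
\]
is $O(H)$. Here $\partial_r(\varpi\theta)=\varpi\psi/\e+O(1)$, while $|v_y|\lesssim|q|$ and $|v_r|\lesssim|q|+|Y|\chi\psi/\e$. Hence $X:=\e^{-1}\iint\chi^2\psi v_y^2$ satisfies $X\lesssim H+\|Y\|X^{1/2}$, that is, $X\lesssim H$. In particular $\int v_y^2\,dy\lesssim H$ for some $r$ with $|r|\le\e$. Integrating $v_{ry}$ from there, and using \eqref{eq:F}, we find
\begin{equation}\label{eq:vy}
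\int v_y(r,y)^2dy\lesssim(1+|r|/\e)H .
\end{equation}

\emph{Step 4: the normal component.} For $|r|\le r_0$ we have $q=w\nabla r+v_y\nabla y$, where $w=v_r-Y\psi/\e$ vanishes at $r=0$ and solves
\[
w_r+\frac2\e\theta w=\frac1\gamma\Big(F+v_{yy}-\frac2\e v_y\Big)+\frac2\e\,\theta\psi\,Y\,\partial_rz_1 .
\]
The function $\theta$ has the sign of $r$ outside an interval of length $O(\e)$. So $|w(r,y)|$ is bounded by a constant times the integral, between $0$ and $r$, of the modulus of the right-hand side. By \eqref{eq:F}, \eqref{eq:vyy} and \eqref{eq:vy},
\[
\int w(r,y)^2dy\lesssim\frac{|r|}\e H+\frac{r^2}{\e^2}\Big(1+\frac{|r|}\e\Big)H+\|Y\|^2 .\qedhere
\]
\end{proof}

The boundedness of $M$ gives only $\int M(e)=O(\|Y\|^2/\e)$. Translation invariance gains a factor $\e$.

\begin{lemma}\label{l:mode}
One has $\big|\int M(e)\,dx\big|\lesssim\|Y\|^2$.
\end{lemma}

\begin{proof}
The contribution of a fold is $\e^{-1}\int Y^2I_\e\,dy$, where
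\[
I_\e(y)=\frac1\e\int\chi^2\psi^2M(\nabla r)\,\frac{dr}{ab}.
\]
The region $\{d\ge d_\e\}$ is negligible, and elsewhere $M$ is regular. The substitution $r=\e s$ therefore shows that $I_\e=I_0+O(\e)$ uniformly, with $I_0$ continuous and independent of $\e$. We must prove that $I_0=0$.

Let $k(y)$ be smooth and put $\phi_i=k\chi^2a^{-2}\,\theta\,\partial_ir$ for $i=1,2$. Differentiate the equation for $\hu$ with respect to $x_i$ and test it with $\phi_i$. Since $\partial_t\partial_i\hu$ is bounded in $L^1$,
\[
Q(\partial_i\hu,\phi_i)=O(1).
\]
We claim that
\begin{equation}\label{eq:Ptest}
P(\partial_i\hu)\lesssim1,\qquad P(\phi_i)\lesssim1/\e .
\end{equation}
Note that $\hm\cdot\nabla\partial_i\hu=\frac\e4\partial_i\hl$. On $\{d\ge d_\e\}$ the two integrands are thus $O(\e)$ and $O(1/\e)$ respectively. On $\{d<d_\e\}$ we have $K_\e=K$ and $|K|=1$, so only the first term of $P$ is present. There
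\[
\partial^2\partial_i\hu+\frac2\e K(\hm\cdot\nabla\partial_i\hu)=\partial_i\Big(\partial^2\hu+\frac12K\hl\Big)-\frac12\hl\,\partial_iK=O\Big(1+\frac1{\e(1+z^2)}\Big),
\]
and
\[
\partial^2\phi_i+\frac2\e K(\hm\cdot\nabla\phi_i)=\frac2{\e^2}a^2\psi\,\phi_i\,(K-\nu^2)+O(1/\e)=O(1/\e).
\]
This proves \eqref{eq:Ptest}. By the Cauchy--Schwarz inequality and Lemma~\ref{l:jk},
\[
\sum_i\int M(\nabla\partial_i\hu,\nabla\phi_i)\,dx=O(\e^{-1/2}).
\]
On the other hand,
\[
\nabla\partial_i\hu=\frac\psi\e\,\partial_ir\,\nabla r+O(1),\qquad\nabla\phi_i=\frac{k\chi^2}{a^2}\,\frac\psi\e\,\partial_ir\,\nabla r+O(1).
\]
So the same sum equals $\e^{-1}\int kI_\e\,dy+O(1)$. Letting $\e\to0$ gives $\int kI_0\,dy=0$ for every $k$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:3}]
By Lemma~\ref{l:jk},
\[
Q(v)=P(v)+\int M(q)+2\int M(q,e)+\int M(e).
\]
Lemma~\ref{l:layer} and the decay of $\psi$ give
\[
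\int_{\{d<2d_\e\}}|q|^2\lesssim\e^{-3}d_\e^4H=\e^{1/2}H,\qquad\int|q||e|\lesssim\|Y\|H^{1/2}.
\]
On $\{d\ge2d_\e\}$ the norm of $e$ is exponentially small compared to $\|Y\|$. Hence, by the second inequality in \eqref{eq:far},
\[
\int_{\{d\ge2d_\e\}}(\hm\cdot q)^2\lesssim\frac\e{d_\e}H=\e^{1/8}H .
\]
With the first inequality in \eqref{eq:far}, Lemma~\ref{l:mode} and Young's inequality, we obtain for small $\e$
\begin{equation}\label{eq:QH}
Q(v)\ge cH-C\|Y\|^2 .
\end{equation}
For $\e\le r\le r_0$, in the notation of Lemma~\ref{l:layer},
\[
v(r,y)-v(-r,y)=Y(y)\int_{-r}^r\frac\psi\e\,dr'+\int_{-r}^rw\,dr',
\]
and the coefficient of $Y$ is bounded below. Square, integrate in $y$, and average over $r\in(s/2,s)$. For every fixed $s\le r_0$ and small $\e$ this gives
\[
\|Y\|^2\lesssim sH+s^{-1}\|v\|^2,
\]
with a constant independent of $s$. Choosing $s$ small, we deduce from \eqref{eq:QH} and \eqref{eq:gradH} that
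\[
Q(v)\ge c\,\e\|\nabla v\|^2-C\|v\|^2 .
\]
Finally $\hl\ge-2/\e$, so that $Q(v)\ge\e\|\Delta v\|^2-\frac2\e\|\nabla v\|^2$. A convex combination of the last two bounds, with weight $c\e^2/4$ on the second, concludes the proof.
\end{proof}

\subsection{The spectral bound implies convergence}

\begin{proof}[Proof of Theorem~\ref{t:main}(ii)]
Take $\hu$ from Proposition~\ref{p:2} with $n\ge5$, and set $u_\e^0=\hu(0)$. The difference $v=u_\e-\hu$ is periodic and satisfies
\[
\frac12\frac d{dt}\|v\|^2+Q(v)+\frac2\e\int3(\hm\cdot\nabla v)|\nabla v|^2+|\nabla v|^4\,dx=O(\e^n)\|v\| .
\]
The field $\hm$ is bounded, and $\int|\nabla v|^3\lesssim\|v\|\,\|\Delta v\|^2$ by the Gagliardo--Nirenberg inequality. By Proposition~\ref{p:3},
\[
\frac d{dt}\|v\|^2+\Big(c\,\e^3-\frac C\e\|v\|\Big)\|\Delta v\|^2\le C\|v\|^2+C\e^{2n}.
\]
As long as $\|v\|\le c\e^4/2C$, Gronwall's lemma yields
\begin{equation}\label{eq:err}
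\|v(t)\|^2+\e^3\int_0^t\|\Delta v\|^2\lesssim\|v(0)\|^2+\e^{2n}=o(\e^8).
\end{equation}
By continuity, \eqref{eq:err} holds on all of $[0,T]$ for small $\e$. Since $|\hu-u|\lesssim\e$, this proves the $L^2$ estimate.

By \eqref{eq:ansatz}, the energy density of $\hu$ is $O(\e)$ away from the folds, and near a fold it is $a^4\psi^2/\e+O(\e+(1+z^2)^{-1})$. As $\int\psi^2dz=\frac43$, we get $E_\e(\hu)\to E(u)$ uniformly in time. Moreover
\[
\big|E_\e(u_\e)^{1/2}-E_\e(\hu)^{1/2}\big|\lesssim\e^{-1/2}\big(\|\Delta v\|+\|\Delta v\|^2\big),
\]
and the right-hand side tends to zero in $L^1(0,T)$ by \eqref{eq:err}. The functions $t\mapsto E_\e(u_\e(t))$ are nonincreasing and $E(u(t))$ is continuous. Hence the energies converge at every $t\in(0,T)$.

At such a time $\nabla u_\e\rightharpoonup\nabla u$ in $L^4$ and $|\nabla u_\e|^2\to1$ in $L^2$, so the gradients converge strongly in $L^4$. Finally, for $0<t_1<t_2<T$, Lemma~\ref{l:grad} gives
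\[
\int_{t_1}^{t_2}\|\partial_tu_\e\|^2=E_\e(u_\e(t_1))-E_\e(u_\e(t_2))\longrightarrow\int_{t_1}^{t_2}\|\partial_tu\|^2 .
\]
The weak convergence of the velocities is therefore strong.
\end{proof}

\begin{remark}
If $u_\e(0)=\hu(0)$, estimate \eqref{eq:err} justifies the expansion of Proposition~\ref{p:2} to any prescribed order.
\end{remark}

\section{Examples and further comments}\label{s:cor}

\subsection{An explicit criterion for stability}

\begin{proposition}\label{p:crit}
Consider a ray of length $\ell$. Let $\alpha_0,\alpha_1$ and $\kappa_0,\kappa_1$ be the half-angles and the curvatures of the folds at its ends, and let $\omega_{\min},\omega_{\max}$ be the extreme values of $\omega$ on it. If every ray satisfies
\[
\frac43\,\ell\,\Big(\frac{\omega_{\max}}{\omega_{\min}}\Big)^2\max_{i=0,1}\big(|\kappa_i|\sin\alpha_i\big)<\cos2\alpha_0+\cos2\alpha_1,
\]
then the fold pattern is stable.
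\end{proposition}

\begin{proof}
Let $A$ be a primitive of $\omega$ along the ray. Take $\zeta$ affine in $A$, with the end values required in \eqref{eq:st}. Then $|\zeta|<1$ and
\[
-2\partial_m\zeta\ge2(\cos2\alpha_0+\cos2\alpha_1)\frac{\omega_{\min}}{\ell\,\omega_{\max}}.
\]
By \eqref{eq:width} and \eqref{eq:stress}, the function $\omega(\lambda+2\zeta\Delta u)=\omega\lambda+2\zeta\partial_m\omega$ is also affine in $A$. At the ends, \eqref{eq:stress} and \eqref{eq:curv} give $|\lambda+2\zeta\Delta u|=\frac83|\kappa_i|\sin\alpha_i$. Therefore, on the whole ray,
\[
|\lambda+2\zeta\Delta u|\le\frac83\,\frac{\omega_{\max}}{\omega_{\min}}\max_i\big(|\kappa_i|\sin\alpha_i\big)<-2\partial_m\zeta .\qedhere
\]
\end{proof}

In particular, a zigzag with any number of straight parallel folds and constant $\alpha<\pi/4$ is a stable stationary pattern. The map $\mathcal P$ of Proposition~\ref{p:1} is locally invertible around it on any interval $[0,T]$. Theorem~\ref{t:main}(ii) thus applies on $[0,T]$ to all smooth perturbations of the zigzag which are small enough, depending on $T$.

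\subsection{The case of a single facet}

Let $N=1$, with a valley at $x_1=0$. Put $h(y)=u(L/2,y)$ and $h'=\cos\alpha$. Then
\begin{equation}\label{eq:one}
u\Big(\frac L2+s,\ y+s\cot\alpha(y)\Big)=h(y)+\frac s{\sin\alpha(y)},\qquad|s|\le\frac L2 .
\end{equation}
This formula defines a fold pattern precisely when $0<h'<1$ and $L|\partial_y\cot\alpha|<2$. Changing variables, and discarding total derivatives, we find
\begin{equation}\label{eq:oneE}
E(u)=\frac83\int_0^1(1-h'^2)^{3/2}dy,\qquad\|\partial_tu\|^2=2L\int_0^1(\partial_th)^2dy .
\end{equation}
By Lemma~\ref{l:grad} the fold flow is
\begin{equation}\label{eq:scalar}
L\,\partial_th=-4\,\partial_y\Big(h'\sqrt{1-h'^2}\Big)=\frac{4\cos2\alpha}{\sin\alpha}\,h'' .
\end{equation}
If $\alpha<\pi/4$ everywhere, the pattern is stable by Proposition~\ref{p:crit}, since the folds are straight. Conversely, stability implies forward parabolicity by Lemma~\ref{l:lin}. So for $N=1$ Theorem~\ref{t:main} covers exactly the range in which the limit equation is strictly forward parabolic.

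Suppose that initially $0<\alpha_-\le\alpha\le\alpha_+<\pi/4$. The maximum principle preserves these bounds, so \eqref{eq:scalar} has a global smooth solution. It also shows that $\|\partial_th\|_\infty$ does not increase. If
\[
L^2\|\partial_th(0)\|_\infty<8\cos2\alpha_+\sin^2\alpha_-,
\]
then $L|\partial_y\cot\alpha|<2$ for all times, and the convergence holds on every bounded time interval.

\begin{remark}
In this example $\lambda=-2\sigma\cos2\alpha\,\Delta u$ at the ends of a ray, and $\Delta u$ has constant sign along it. So $\lambda$ is negative somewhere, unless all the rays are parallel. The local instability described in the introduction is present in every moving solution with $N=1$.
\end{remark}

\subsection{Folds beyond the right angle}

The scheme of Sandier and Serfaty \cite{SS04,Se11} requires that, when $u_\e\to u$, the lower limit of $\|\nabla_{L^2}E_\e(u_\e)\|$ be at least the slope of the limit energy at $u$. This fails for \eqref{eq:ag}, even when the energies converge.

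\begin{proposition}
Let $\beta=\cos\alpha$ with $\pi/4<\alpha<\pi/2$, and let $u$ be the zigzag \eqref{eq:one} with $h(y)=\beta y$. There are stationary solutions $u_\e$ of \eqref{eq:gf} with $u_\e\to u$ uniformly and $E_\e(u_\e)\to E(u)$. However, there are also fold patterns $u_k\to u$ such that
\[
\liminf_{k\to\infty}\frac{E(u)-E(u_k)}{\|u-u_k\|}>0 .
\]
\end{proposition}

\begin{proof}
Let $p_\e\ge0$ minimize $\int_0^L\e p'^2+\e^{-1}(p^2-\sin^2\alpha)^2$ in $H^1_0(0,L)$. By the one-dimensional Modica--Mortola argument, $p_\e\to\sin\alpha$ in $L^1$ and the minimum tends to $\frac83\sin^3\alpha$. Extend $p_\e$ to an odd $2L$-periodic function, and put $u_\e=\beta x_2+\int_{L/2}^{x_1}p_\e$. The Euler--Lagrange equation $\e p_\e''=\frac2\e(p_\e^2-\sin^2\alpha)p_\e$ shows that $u_\e$ is stationary. This proves the first assertion.

For the second, define $u_k$ by \eqref{eq:one} with $h_k(y)=\beta y+\delta k^{-2}\sin(2\pi ky)$. If $\delta>0$ is small, these are fold patterns for all $k$. The function $p\mapsto(1-p^2)^{3/2}$ has negative second derivative at $\beta<1/\sqrt2$. Hence \eqref{eq:oneE} gives $E(u)-E(u_k)\gtrsim k^{-2}$. At the point of $u_k$ with parameters $(s,y)$ in \eqref{eq:one},
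\[
u_k-u=h_k(y)-\beta y+s\,\frac{1-\cos(\alpha_k(y)-\alpha)}{\sin\alpha_k(y)}=O(k^{-2}).\qedhere
\]
\end{proof}

In particular, limits of solutions of \eqref{eq:gf} need not be curves of maximal slope for $E$.

\begin{remark}
We do not know whether Theorem~\ref{t:main}(ii) remains true if one assumes only that the initial data and their energies converge. Such data may contain many additional weak folds, and their study would presumably require the theory of entropy solutions developed in \cite{DO03,GL20,TWW}.
\end{remark}

\end{document}
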